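# The generic rank of large tensors

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the Abo–Ottaviani–Peterson conjecture on secant varieties of Segre varieties for every tensor format whose third largest dimension exceeds a constant depending only on the order. In particular, for all sufficiently large $a$ and all $a\le b\le c\le (a-1)(b-1)+2$, a general complex $a\times b\times c$ tensor has rank exactly $\lceil abc/(a+b+c-2)\rceil$. The proof is by coalescence of interpolation nodes and uses no computer calculation.

## 1. Introduction

Let $k\ge3$ and $2\le n_1\le\dots\le n_k$. Let $\Sigma_r\subset\mathbb C^{n_1}\otimes\dots\otimes\mathbb C^{n_k}$ be the closure of the set of tensors of rank at most $r$. Put
$$N=\prod_{i<k}n_i,\qquad m=\sum_{i<k}(n_i-1),\qquad c=n_k,\qquad r^*=\frac{Nc}{m+c}.$$
Since $\dim\Sigma_1=m+c$, we have
$$\dim\Sigma_r\le\min\{r(m+c),\,Nc\}.\tag{1}$$
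The format is *balanced* if $c\le N-m+1$. For unbalanced formats the dimensions of all $\Sigma_r$ are known [CGG02, AOP].

**Conjecture** (Abo–Ottaviani–Peterson [AOP]). For balanced formats, equality holds in (1) for every $r$, except in the formats $(3,4,4)$, $(3,2p+1,2p+1)$ and $(2,2,n,n)$.

The conjecture predicts that the rank of a general tensor is $\lceil r^*\rceil$. For $k=3$ this question goes back to Strassen [St] and is Conjecture 5.1 of Friedland [Fr]. See [PSS, §5.1] for a recent statement of it as an open problem.

### Previous results

- Strassen [St] treated three-factor formats satisfying divisibility conditions. Lickteig [Li] settled $n\times n\times n$ and determined the generic rank asymptotically for $k=3$.
- Catalisano, Geramita and Gimigliano [CGG11] settled $2\times\dots\times2$.
- Abo, Ottaviani and Peterson [AOP] settled $r\le6$. For $n\times\dots\times n$ they settled all $r$ outside a window of length about $n$ around $r^*$.
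- For arbitrary formats, Gesmundo [Ge] treated $r$ up to a fraction of $r^*$. Blomenhofer and Casarotti [BC] proved equality in (1) whenever $|r-r^*|\ge m+c$. There is a shorter window when the product of the other factors is known to be non-defective [ABGO].
- Computations give the generic rank for $k=3$ and $n_3\le14$ [Fr], and the cases $r<r^*$ for $Nc\le15000$ [COV].

The general results all leave a window around $r^*$ that grows with the format. We close this window for all large formats.

**Theorem.** *For every $k\ge3$ there is a constant $a_0(k)$ such that, for every balanced format with $n_{k-2}\ge a_0(k)$ and every $r$,*
$$\dim\Sigma_r=\min\{r(m+c),\,Nc\}.$$
*In particular, the generic rank and the maximal border rank both equal*
$$\left\lceil\frac{n_1\cdots n_k}{n_1+\dots+n_k-k+1}\right\rceil .$$

There is no divisibility hypothesis, and no restriction on the ratios of the dimensions beyond balance. The constant $a_0(k)$ is effective but very large. We do not prove the full conjecture: for each $k$, finitely many tuples $(n_1,\dots,n_{k-2})$ are not covered. All the known balanced exceptions lie in those families.

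**Corollary.** *In the formats of the Theorem, a general tensor of rank $r\le r^*-1$ has a unique decomposition into $r$ rank-one terms.*

*Proof.* Massarenti and Mella [MM, Theorem 1.5] show that an $n$-dimensional projective variety with non-degenerate Gauss map is $r$-identifiable if its $(r+1)$-st secant variety has dimension $(r+1)(n+1)-1$. The Segre variety is smooth and nonlinear, so its Gauss map is non-degenerate. ∎

### Method

Hasırcıoğlu, Gómez-Vilardebó and Gündüz [HGG], building on Lorentz [Lo], prove that certain tensor-product Hermite interpolation matrices are generically invertible. They let the nodes coalesce. Conditions that become dependent then shift to unused positions and fill blocks of coefficients in a prescribed zig-zag order.

By Terracini's lemma, our problem is also one of tensor-product Hermite interpolation. The classical splitting method [St, Li, AOP] distributes whole tangent spaces among the slices of the tensor, and so incurs a rounding error in each slice. We remove this error in two ways.

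- When a slice holds many tangent spaces, we coalesce nodes so that a prescribed number of conditions overflows into another slice (§3).
- When a slice holds few tangent spaces, we use a hierarchical limit in which the conditions fill coordinates in wrap-around order (§4).

## 2. Reduction to two propositions

Fix $k$ and write $a=n_{k-2}$, $b=n_{k-1}$. Throughout, $a$ is sufficiently large in terms of $k$, and constants in $O(\cdot)$ depend only on $k$. Note that $b\le m\le(k-1)b$.

Write $U=U_0\otimes A\otimes B$ for the product of the first $k-1$ factors, where $\dim A=a$ and $\dim B=b$. Let $X$ be the standard product basis of $U_0$, and fix $x_0\in X$. Two elements of $X$ are *neighbours* if they differ in exactly one factor. Each has $z=m-(a+b-2)$ neighbours. For $k=3$ we have $U_0=\mathbb C$ and $z=0$.

Let $Y\subset U$ be the set of nonzero decomposable tensors, whose elements we call *points*. For a point $y_l=x_l\otimes\alpha_l\otimes\beta_l$, let $T_l$ be the tangent space to $Y$. It has dimension $m+1$ and is spanned by the tensors obtained by changing one factor of $y_l$.

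We use semicontinuity constantly. A lower bound for the generic dimension of a span may be checked at any specialization of the parameters. Finitely many such bounds on one irreducible parameter space may be checked at *different* specializations.

It suffices to prove equality in (1) for $\Sigma_R$ with $R\in\{\lfloor r^*\rfloor,\lceil r^*\rceil\}$. Fix such an $R$ and put
$$q=N-R,\qquad H=\langle y_1,\dots,y_R\rangle .$$
For $r\le R$, let $\mathsf M(r,n)$ be the statement that, for general $y_1,\dots,y_R\in Y$ and $\gamma_1,\dots,\gamma_r\in\mathbb C^n$,
$$\dim\Big(H\otimes\mathbb C^n+\sum_{l\le r}T_l\otimes\gamma_l\Big)\ge Rn+\min(rm,qn).\tag{2}$$
Equivalently, the map $\bigoplus_{l\le r}T_l/\langle y_l\rangle\to (U/H)\otimes\mathbb C^n$ given by $(v_l)\mapsto\sum v_l\otimes\gamma_l$ has maximal rank. By Terracini's lemma, we must prove $\mathsf M(R,c)$.

If $c=N-m+1$, then $R\in\{c-1,c\}$, and taking the $\gamma_l$ to be distinct basis vectors proves the claim. So assume $c\le N-m$. Then $c\le r^*\le N-m$, and
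$$m\le q\le\frac{Nm}{m+c}+1\le\Big(1-\frac1k\Big)N+1.\tag{3}$$

**Proposition A.** *There is an integer $S=S(k)$ with the following property. If $q\ge Sm$, $\ m/k\le n<2m$, $\ r\le R$ and $|rm-qn|\le3m$, then $\mathsf M(r,n)$ holds.*

**Proposition B.** *If $q\le Sm$ and $q\le r\le\min(2q,R)$, then $\mathsf M(r,n)$ holds for every $n$.*

*Proof of the Theorem.* Suppose first that $c<2m$. Then $q\ge N/3-1\ge Sm$. Also $c\ge m/k$ and $|Rm-qc|=|R(m+c)-Nc|<3m$. So Proposition A applies.

Now suppose $c\ge2m$. Write $c=jm+n$ with $j\ge1$ and $m\le n<2m$. Then $n\le2c/3$, so
$$q\le\lfloor qn/m\rfloor\le\lceil qn/m\rceil\le\min\{2q,\ \tfrac23r^*+3\}\le R .$$
The two propositions therefore give $\mathsf M(q,m)$, $\mathsf M(\lfloor qn/m\rfloor,n)$ and $\mathsf M(\lceil qn/m\rceil,n)$.

Split $\mathbb C^c=(\mathbb C^m)^j\oplus\mathbb C^n$ and specialize each $\gamma_l$ into one summand. If $Rm\le qc$, then $R\le jq+\lfloor qn/m\rfloor$, and we can make the map injective on every summand. If $Rm\ge qc$, then $R\ge jq+\lceil qn/m\rceil$, and we can make it surjective on every summand. ∎

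## 3. Proof of Proposition A

Call the coordinates of $\mathbb C^n$ *slices*. Give them *targets* $q_1=rm-(n-1)q$ and $q_j=q$ for $j>1$. Then $|q_j-q|\le3m$, and the right side of (2) equals $\sum_j\min(N,R+q_j)$.

### 3.1 Packets and coalescence

A *state* consists of the following data:

- a set $J$ of slices;
- the points $y_1,\dots,y_R$, whose factors are parameters subject to some linear relations;
- a list of *packets*.

A packet is a subspace of $U$ spanned by vectors that depend polynomially on the parameters, together with an integer called its *size*. We require the sizes to add up to $\sum_{j\in J}q_j$.

The state is *good* if, for general parameters and general $\gamma_P\in\mathbb C^J$,
$$\dim\Big(H\otimes\mathbb C^J+\sum_P P\otimes\gamma_P\Big)\ge\sum_{j\in J}\min(N,R+q_j).\tag{4}$$
The initial state has all $n$ slices, no relations, and the packets $T_1,\dots,T_r$, each of size $m$. We call these packets *singles*. We must show that the initial state is good. We use two operations.

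**Splitting.** Partition $J$ and the list of packets into two parts with matching totals. If both resulting states are good, then so is the original state: specialize each $\gamma_P$ into the corresponding summand.

**Creating a family.** Choose some disjoint pairs $(T_p,T_l)$ of singles. Choose also $h\ge0$ points $y_u$, called *helpers*, which occur in no packet of the state and are subject to no relation so far. Impose
$$y_p=x\otimes\alpha_p\otimes\beta_p,\qquad y_l=x\otimes(\alpha-\alpha_p)\otimes\beta_l,\qquad y_u=x\otimes\alpha\otimes\beta_u .$$
Here $x$ and the *axis* $\alpha$ are common to the whole family. For each pair, replace $T_p$ and $T_l$ by two new packets:

- the *double* $T_p+T_l$, of size $2m-h-2$;
- the *overflow*, of size $h+2$, spanned by $x\otimes\alpha_p\otimes\beta_l$, by $x\otimes\alpha_l\otimes\beta_p$, and by the $h$ vectors $x\otimes\alpha_p\otimes\beta_u$.

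**Lemma 1.** *If the new state is good, then so is the old one.*

*Proof.* The overflow $O$ lies in $(T_p+H)\cap(T_l+H)$. For the last $h$ vectors this follows from
$$x\otimes\alpha_p\otimes\beta_u=y_u-x\otimes\alpha_l\otimes\beta_u .$$
Take $\gamma_p=\gamma$ and $\gamma_l=\gamma+\varepsilon\gamma'$. For $\varepsilon\ne0$ the span in (4) contains $O\otimes\gamma'$. Add these vectors to the spanning list and let $\varepsilon\to0$. ∎

Points of singles are never subject to relations. After a splitting, relations imposed in one part do not apply to the other part.

### 3.2 Splitting down to at most seven slices

Choose $d$ with $3\cdot2^d\le n<6\cdot2^d$. Divide the slices into a right half of $2\lfloor n/4\rfloor$ slices and a left half that contains slice $1$. Divide each half into $2^{d-1}$ sets of between $3$ and $7$ slices.

These sets, numbered $0,\dots,2^d-1$, are the *leaves* of a complete binary tree. Note that $2^{d-1}\ge m/(12k)$.

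We descend the tree. At each node we create families and then split between the two children. Each double and each overflow is assigned to a leaf when it is created, and follows the path to that leaf.

**The root.** The total target of the right half is even. Let $\delta\in[0,2m)$ be its residue modulo $2m$. Create $\delta/2$ families, each with one pair and no helpers. Spread the doubles evenly over the left leaves and the overflows evenly over the right leaves. Each leaf receives at most $12k+1$ of these packets.

**A node of height $t$, where $1\le t<d$.** For $t=1$, call every leaf *$t$-active*. For $t\ge2$, call a leaf $t$-active if its number is congruent to $2^{\lfloor t/2\rfloor-1}$ modulo $2^{\lfloor t/2\rfloor}$. A leaf is active for at most three values of $t$. Each child of the node contains
$$w_t=2^{\lfloor(t-1)/2\rfloor}$$
leaves that are $t$-active.

Put $L=20k$. Create $L$ families with $w_t$ pairs each and with helper numbers $h_1,\dots,h_L$. Create one further family with one pair and $h_0$ helpers. Within each family, send the doubles to distinct $t$-active leaves of the left child, and the overflows to distinct $t$-active leaves of the right child.

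The helpers contribute
$$\eta=h_0+w_t(h_1+\dots+h_L)$$
to the total size sent to the right. Choose $\eta\in[0,m)$ so that the target of the right child is congruent modulo $m$ to the total size of all doubles and overflows assigned to it. Realize this $\eta$ with $h_0<w_t$ and with $h_1,\dots,h_L$ as equal as possible. Then every $h_i\le b/10$.

**Distributing the singles.** Each leaf is assigned at most $E=12k+1+3(L+1)$ doubles and overflows in total.

At any node, including the root, define the *deficit* of a child as its target minus the sizes of its doubles and overflows. The deficit is at least $(3S-3-2E)m$ per leaf, so it is positive for large $S$. The right deficit is divisible by $m$ by construction. The two deficits add up to $m$ times the number of singles left after forming the pairs. So there are enough singles to form the pairs, and the remaining singles can be divided to match both targets.

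**The supply of helpers.** We have $\sum_t1/w_t\le4$ and $\sum_tw_t=O(\sqrt m)$. Hence the state reached at a leaf has the following properties.

- **(F1)** Each family has at most one packet in the leaf, and at most $b/10$ helpers.
- **(F2)** There are $O(m)$ helpers in total, fewer than $m$ pairs created at the root, and $O(\sqrt m)$ other pairs.

In §3.3 we use $O(m)$ further helpers. None of these bounds depends on $S$.

At the root, each half receives at least $(3S-3-2E)m/(12k)$ singles. Their points are available as helpers in the other half. So for large $S=S(k)$ there are enough helpers along every path.

It remains to prove that the state at each leaf is good.

### 3.3 Balancing a leaf

Renumber the slices of the leaf by $\mathbb Z/\nu$, where $3\le\nu\le7$. Put $\sigma=q/(m|X|)$. By (3) and the inequality $m+c\ge a+2b-2$,
$$\sigma m\le\Big(1-\frac1k\Big)ab+1,\qquad \sigma\le\frac{ab}{a+2b}+2.\tag{5}$$
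We distinguish two cases.

- **Case I:** $a\le b/2$. Then $\sigma\le\min(a/2,\,b/5)+2$. We use two colours, $0$ and $1$.
- **Case II:** $a>b/2$. Then $\sigma\le\min(2a/5,\,b/3)+2$. We use only the colour $0$.

Let $L'=L'(k)$ be a constant fixed below. For each slice $j$, create $L'$ new families with one pair each. Put their doubles in slice $j$ and their overflows in slice $j+1$. Their helper numbers are chosen below. For large $S$ there are enough singles to do this.

Give each slice the same number of the remaining singles, leaving fewer than $\nu$ over. Assign to these singles *positions* in $X$ and colours, distributing them as evenly as possible over all (position, colour) pairs. Use the same pattern in every slice.

Put the leftover singles, and the at most $E$ inherited doubles and overflows, in slice $0$. Give the leftover singles and all doubles position $x_0$ and colour $0$.

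Now specialize the $U_0$-factor of each single to its position. Specialize the factor $x$ of every family, old or new, to $x_0$.

Let $G(j,x)$ be the set of points that belong to singles or doubles of slice $j$ at position $x$. Then
$$|G(j,x)|=\sigma+O(1)\le m .$$
For each ordered pair $(p,l)$ of points of $G(j,x)$ lying in different packets, call
$$x\otimes\alpha_p\otimes\beta_l\in T_p\cap T_l$$
a *spill*. It is *sent* from slice $j$ to slice $j+1$ if the two colours differ, and to slice $j+2$ otherwise. Define the *load* of slice $j$ by
$$\ell_j=(\text{total size of its packets})-(\text{number of spills sent})+(\text{number of spills received}).$$
Then $\sum\ell_j=\sum q_j$.

**Lemma 2.** *The constant $L'$ and the new helper numbers, each at most $b/10$, can be chosen so that $\ell_j=q_j$ for all $j$.*

*Proof.* First take all the new helper numbers to be $0$. Without the leftover singles and the inherited doubles and overflows, the loads would be equal by cyclic symmetry.

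There are at most $E+6$ of these exceptional packets. Each has size at most $2m$ and contributes at most two points to the sets $G(j,x)$. Each such point is involved in at most $2m$ spills. Hence $|\ell_j-q_j|\le C_1m$, where the integer $C_1$ depends on $k$ but not on $L'$.

Taking partial sums, we find integers $0\le\varphi_j\le7C_1m$ with
$$\ell_j-\varphi_j+\varphi_{j-1}=q_j .$$
Each helper given to a new family of slice $j$ moves one unit of load from slice $j$ to slice $j+1$. Take $L'=140C_1k$ and spread $\varphi_j$ helpers evenly over these $L'$ families. ∎

We now coalesce all the packets of each slice. For a single or double $P$ of colour $\chi$ in slice $j$, take
$$\gamma_P=\mathbf e_j+\varepsilon\chi\,\mathbf e_{j+1}+\varepsilon^2t_P\,\mathbf e_{j+2},$$
where the scalars $t_P$ are distinct. For an overflow in slice $j$, take $\gamma_P=\mathbf e_j$.

If $v$ is a spill between $P$ and $P'$, then the span in (4) contains $v\otimes(\gamma_P-\gamma_{P'})$. After rescaling, this vector tends to $v\otimes\mathbf e_{j'}$ as $\varepsilon\to0$, where $j'$ is the slice that receives $v$.

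So the left side of (4) is generically at least $\sum_j\dim V_j$, where $V_j\subset U$ is spanned by $H$, the packets of slice $j$, and the spills received by slice $j$. The next lemma therefore completes the proof of Proposition A.

### 3.4 One slice

**Lemma 3.** *For each $j$, generically $\dim V_j\ge\min(N,R+q_j)$.*

*Proof.* Call a point *fresh* if it belongs to no family and to no packet of the leaf. Let $R'$ be the number of points that are not fresh. The fresh points are general in $Y$ and independent of all other parameters, so each of them enlarges any proper subspace spanned by the other vectors. It therefore suffices to omit them and obtain dimension $R'+q_j$.

The remaining span is a direct sum of subspaces of the spaces $x\otimes A\otimes B$, for $x\in X$. Fix $x$ and write $G=G(j,x)$ and $g=|G|$. Let $A_G$ and $B_G$ be the spans of the $\alpha_p$ and of the $\beta_p$ with $p\in G$. The summand at $x$ contains
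$$D_x=A_G\otimes B+A\otimes B_G,\qquad \dim D_x=g(a+b-1)-g(g-1).$$
It also contains the following list $\mathcal L_x$ of rank-one matrices:

1. the matrices $\alpha_p\otimes\beta_p$ for $p\in G(j,x')$, where $x'$ is a neighbour of $x$;
2. the non-fresh points at position $x$, except the points of $G$ and the helpers of families having a double in slice $j$;
3. the spills received at position $x$;
4. if $x=x_0$, the spanning vectors of the overflows in slice $j$.

*The exact count.* Let $g_j=\sum_x|G(j,x)|$. Distinct doubles of the leaf belong to distinct families. Therefore item 2 contributes $R'-g_j-\sum h$ entries over all $x$, where the sum runs over the doubles of slice $j$. Item 1 contributes $zg_j$ entries. Finally, $\sum_xg(g-1)$ is the number of spills sent plus twice the number of doubles. Adding up,
$$\sum_x\big(\dim D_x+|\mathcal L_x|\big)=R'+\ell_j=R'+q_j .$$
So it suffices to show that each $\mathcal L_x$ is independent modulo $D_x$, that is, in $(A/A_G)\otimes(B/B_G)$.

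*There is enough room.* We have $\dim D_x=\sigma(a+b)-\sigma^2+O(m)$. Item 1 has $z\sigma+O(m)$ entries, item 3 has $\sigma^2+O(m)$, and items 2 and 4 have $O(m)$. By (5), and since $a$ is large,
$$\dim D_x+|\mathcal L_x|\le\sigma m+O(m)\le ab.\tag{6}$$

*General entries.* The following entries are general rank-one matrices, independent of one another, of the other entries of $\mathcal L_x$, and of $D_x$:

- the entries of item 1;
- the points of pairs created at the root that have no packet in the leaf;
- the points of singles in slices that send no spills to slice $j$.

By (6) these can be added last, so we discard them.

*The remaining entries.* Specialize the vectors $\beta_u$ of the helpers as follows. List the helpers family by family, and assign to them $\lfloor b/10\rfloor$ general vectors in cyclic order. Each of these vectors is then used by $O(1)$ helpers, all from distinct families.

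Group the remaining entries into *columns* according to their factor in $B$. The spills come from $G(j-1,x)\cup G(j-2,x)$ in Case I, and from $G(j-2,x)$ in Case II. By (F2), the number of columns is at most
$$2\sigma+b/10+O(\sqrt m)\quad\text{in Case I},\qquad \sigma+b/10+O(\sqrt m)\quad\text{in Case II}.$$
In both cases this is at most $b-g$. The $B$-factors of the columns are general and do not belong to points of $G$, so they are independent modulo $B_G$. It remains to check that, within each column, the $A$-factors are independent modulo $A_G$. There are three kinds of column.

- *The column of a point $l$ in a pair with no packet in the leaf.* It has the single factor $\alpha_l$, which is general relative to $A_G$.

- *The column of any other point $l$ that is not a helper.* Its factors are $\alpha_p$ for distinct points $p$. These points are $l$ itself, the points forming a received spill with $l$, and possibly the partner of $l$. Together with $G$ they involve at most one pair from each family, so all these vectors are jointly general. Their number is at most $\sigma/2+O(1)$ in Case I and $\sigma+O(1)$ in Case II. In both cases this is at most $a-g$.

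- *A helper column.* It involves $O(1)$ distinct families, none of which has a double in slice $j$. Each contributes its axis, and also one vector $\alpha_p$ if it has an overflow in slice $j$. These $O(1)$ vectors are jointly general relative to $A_G$. ∎

## 4. Proof of Proposition B

Put $\theta=m/q\in[1/S,1]$. Let $u_1,\dots,u_q$ be the standard basis of $\mathbb C^q$, and call its indices *labels*.

We first construct $m$-element sets of labels $I_1,\dots,I_r$ such that every label lies in $\lfloor\theta r\rfloor$ or $\lceil\theta r\rceil$ of them. Then, for each large real $\tau$, we construct points $y_1,\dots,y_r$ and a surjection $\Phi:U\to\mathbb C^q$ with the following two properties.

- **(a)** As $\tau\to\infty$, the space $\Phi(T_l)$ tends to $\langle u_t:t\in I_l\rangle$.
- **(b)** For each fixed $\tau$, the $R$-dimensional space $\ker\Phi$ is a limit of spaces $\langle y_1,\dots,y_r,y_{r+1},\dots,y_R\rangle$ with all $y_l\in Y$.

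These properties suffice. For general $\gamma_l$,
$$\dim\sum_l\langle u_t:t\in I_l\rangle\otimes\gamma_l=\sum_t\min\big(n,\#\{l:t\in I_l\}\big)=\min(rm,qn).$$
By (a), for large $\tau$ the inequality (2) holds with $\ker\Phi$ in place of $H$. By (b) and semicontinuity, (2) itself follows.

### 4.1 Classes and reserved labels

Put
$$K=8S,\qquad\Delta=4S+2,\qquad a'=\Big\lfloor\frac a{8K^2}\Big\rfloor,\qquad b'=\Big\lfloor\frac b{8K^2}\Big\rfloor,\qquad m'=a'+b'-2 .$$
Divide the $r$ points into $K$ *classes* of nearly equal sizes $\rho_\kappa$. Since $a$ is large and $m\le r\le2Sm$,
$$2/\theta\le\rho_\kappa\le2r/K,\qquad\rho_\kappa\le a'b'-m',\qquad 2\Delta\le a' .$$

For each class $\kappa$, choose subspaces
$$A_\kappa=\langle e_{\kappa,0},\dots,e_{\kappa,a'-1}\rangle,\qquad B_\kappa=\langle f_{\kappa,0},\dots,f_{\kappa,b'-1}\rangle ,$$
using disjoint sets of basis vectors of $A$ and $B$ for different classes. Call the other basis vectors of $A$ *outer rows*, and the other basis vectors of $B$ *outer columns*. Split the outer rows into nearly equal halves $\mathcal E_1,\mathcal E_2$, and the outer columns into nearly equal halves $\mathcal F_1,\mathcal F_2$.

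A *cell* is a product basis vector of $U$. We omit its $U_0$-factor when that factor is $x_0$.

Reserve distinct labels as follows.

- For each $\kappa$, reserve $m'$ labels for the class $\kappa$.
- For each ordered pair $\kappa\ne\lambda$, attach a label to each of the $a'+b'-1$ cells of the form $e_{\kappa,0}\otimes f_{\lambda,i}$ or $e_{\kappa,i}\otimes f_{\lambda,0}$. Labels of the first form are reserved for $\kappa$, and labels of the second form for $\lambda$. The label of $e_{\kappa,0}\otimes f_{\lambda,0}$ is thus reserved for both.

The total number $F$ of reserved labels satisfies $F\le K^2(a'+b')\le m/4$. Each class has $K(a'+b')-2$ labels reserved for it.

For each class, introduce one *lane* for each outer row, each outer column, and each neighbour of $x_0$. The number of lanes of a class is
$$\mu=m-\big(K(a'+b')-2\big).$$

### 4.2 The sets $I_l$

**Lemma 4.** *There are integers $d_{\kappa t}\in[\theta\rho_\kappa/4,\ \rho_\kappa]$ such that $d_{\kappa t}=\rho_\kappa$ whenever $t$ is reserved for $\kappa$, and*
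$$\sum_td_{\kappa t}=m\rho_\kappa,\qquad\sum_\kappa d_{\kappa t}\in\{\lfloor\theta r\rfloor,\lceil\theta r\rceil\}.$$

*Proof.* For a reserved label $t$, let $s_t$ be the total size of the classes for which it is reserved. Then $s_t\le4r/K\le\theta r/2$. Put $\xi_{\kappa t}=1$ for those classes, and
$$\xi_{\kappa t}=\frac{\theta r-s_t}{r-s_t}$$
for the other classes. Then
$$\theta/2\le\xi_{\kappa t}\le1,\qquad|\xi_{\kappa t}-\theta|\le1-\theta,\qquad\sum_\kappa\rho_\kappa\xi_{\kappa t}=\theta r .$$

For an unreserved label $t$, put
$$\xi_{\kappa t}=\theta-\frac1{q-F}\sum_{t'\text{ reserved}}(\xi_{\kappa t'}-\theta).$$
Since $F/(q-F)\le\theta/3$, this differs from $\theta$ by at most $\theta(1-\theta)/3$. So it also lies in $[\theta/2,1]$.

The matrix $(\rho_\kappa\xi_{\kappa t})$ has row sums $m\rho_\kappa$ and column sums $\theta r$. By Baranyai's rounding lemma [Ba], the entries of any real matrix can be rounded up or down so that every row sum and column sum is also rounded up or down. Apply it, noting that $\lfloor\theta\rho_\kappa/2\rfloor\ge\theta\rho_\kappa/4$. ∎

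We now use McNaughton's wrap-around rule [Mc]. Fix a class $\kappa$ and number its points $l=1,\dots,\rho_\kappa$. List the labels not reserved for $\kappa$, writing each label $t$ exactly $d_{\kappa t}$ times in succession. Cut this list into $\mu$ consecutive segments of length $\rho_\kappa$, one for each lane.

Let $I_l$ consist of the labels reserved for $\kappa$ and the $l$-th entry of each segment. These entries are distinct because $d_{\kappa t}\le\rho_\kappa$. Thus $|I_l|=m$, and every label is used the required number of times. Each segment consists of at most $4/\theta+2\le\Delta$ runs of equal labels.

### 4.3 The points and the map $\Phi$

Take the $l$-th point of class $\kappa$ to be $y_l=x_0\otimes\alpha_l\otimes\beta_l$ with $\alpha_l\in A_\kappa$ and $\beta_l\in B_\kappa$. Choose it generally, subject to the following bounds on its coordinates:
$$\tau^{il}<|\alpha_{l,i}|<2\tau^{il},\qquad\tau^{il}<|\beta_{l,i}|<2\tau^{il}.$$
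These bounds define a nonempty Euclidean open set, which is Zariski dense.

The space $T_l$ is the sum of three kinds of pieces:

- $A_\kappa\otimes\beta_l+\alpha_l\otimes B_\kappa$;
- $\alpha_l\otimes B_\lambda$ and $A_\lambda\otimes\beta_l$, for $\lambda\ne\kappa$;
- one vector for each lane, namely $e\otimes\beta_l$, $\ \alpha_l\otimes f$, or $x\otimes\alpha_l\otimes\beta_l$.

We define $\Phi$ to suit each kind.

**Diagonal blocks.** Add general rank-one matrices of $A_\kappa\otimes B_\kappa$ to the points of class $\kappa$ until there are $a'b'-m'$ in all. Let $\Lambda_\kappa$ be their span. For each $l$, the other $a'b'-m'-1$ matrices are general, so they span a complement of $A_\kappa\otimes\beta_l+\alpha_l\otimes B_\kappa$. Hence this piece of $T_l$ maps onto $(A_\kappa\otimes B_\kappa)/\Lambda_\kappa$.

Choose $m'$ cells that form a basis of this quotient. Let $\Phi$ vanish on $\Lambda_\kappa$ and send these cells to the $u_t$ with the $m'$ labels first reserved for $\kappa$.

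**Off-diagonal blocks.** In $A_\kappa\otimes B_\lambda$ with $\kappa\neq\lambda$, send each labelled cell to its $u_t$, except that $e_{\kappa,0}\otimes f_{\lambda,0}$ goes to $\tau^{rb}u_t$.

For $l$ in class $\kappa$, the line through $\Phi(\alpha_l\otimes f_{\lambda,i})$ tends to the coordinate line of the label of $e_{\kappa,0}\otimes f_{\lambda,i}$. For $i>0$ the two lines are equal. For $i=0$ the coefficient $\tau^{rb}$ dominates. The same argument applies to $A_\lambda\otimes\beta_l$.

**Lanes.** For $0\le i<\Delta$, define the $i$-th cell of a lane of class $\kappa$ by this table.

| Lane | $i$-th cell |
|---|---|
| outer row $e$ | $e\otimes f_{\kappa,i}$ |
| outer column $f\in\mathcal F_1$ | $e_{\kappa,i}\otimes f$ |
| outer column $f\in\mathcal F_2$ | $e_{\kappa,\Delta+i}\otimes f$ |
| neighbour $x$ of $x_0$ | $x\otimes e_{\kappa,i}\otimes f_{\kappa,0}$ |

Suppose the segment of the lane has the label $t_i$ in the positions $l_i<l\le l_{i+1}$, where $0=l_0<l_1<\cdots$. For each run $i$, send the $i$-th cell to $\tau^{-\omega_i}u_{t_i}$, where
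$$\omega_i=\sum_{h=1}^i\Big(l_h+\frac12\Big).$$

Consider the image of the lane vector of the point $l$. Up to bounded factors and a factor independent of $i$, the coefficient of $u_{t_i}$ has modulus $\tau^{il-\omega_i}$. Passing from $i-1$ to $i$ changes the exponent by $l-l_i-\frac12$. So the exponent has a unique maximum, attained at the $i$ with $l_i<l\le l_{i+1}$. The line through the image therefore tends to the coordinate line of the $l$-th entry of the segment.

**Hubs.** For each label $t$, choose one cell in $\mathcal E_1\times\mathcal F_1$ and one in $\mathcal E_2\times\mathcal F_2$, all distinct. Call them the first and second *hub* of $t$, and send both to $u_t$. There is room for them because $q\le Skb\le ab/9$. The hubs make $\Phi$ surjective, and they do not occur in any vector of any $T_l$.

Send all remaining cells outside the diagonal blocks to $0$, and call these cells *dead*.

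Since $\Phi(y_l)=0$, we have $\dim\Phi(T_l)\le m$. We have found $m$ lines in $\Phi(T_l)$ that tend to the coordinate lines indexed by $I_l$. This proves (a).

### 4.4 The kernel is a limit of spans of points

Fix $\tau$. Call a subspace of $U$ *reachable* if it is a limit, in the Grassmannian, of subspaces that have a basis of points containing $y_1,\dots,y_r$.

If $\Lambda$ is reachable and $y\in Y$, then $\Lambda+\langle y\rangle$ is reachable. Letting a point coalesce with $\Lambda$ gives the following rule.

> **(C)** Let $\Lambda$ be reachable. Suppose a curve in $Y$ satisfies $y(\varepsilon)\equiv\varepsilon^sv+O(\varepsilon^{s+1})\pmod\Lambda$. Then $\Lambda+\langle v\rangle$ is reachable.

Let $\Lambda_0$ be the span of the dead cells and all the $\Lambda_\kappa$. It is reachable, since it has a basis of points containing $y_1,\dots,y_r$.

The cells that were assigned nonzero multiples of the $u_t$ in §4.3 form a basis of $U/\Lambda_0$. Hence $\ker\Phi$ is spanned by $\Lambda_0$ and binomials between such cells with the same label.

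Say that two cells are *linked* if every binomial in them occurs as $v$ in (C), with the congruence holding modulo the dead cells. It suffices to link the two hubs of each label to each other, and every other cell with that label to one of these hubs.

Two cells $e\otimes f$ and $e'\otimes f'$ are linked if one of the corners $e\otimes f'$ and $e'\otimes f$ is dead. Indeed, for any scalar $\zeta$,
$$(e+\varepsilon e')\otimes(f'+\varepsilon\zeta f)=e\otimes f'+\varepsilon\,(\zeta\, e\otimes f+e'\otimes f')+O(\varepsilon^2).$$
All cells of $\mathcal E_1\times\mathcal F_2$ and $\mathcal E_2\times\mathcal F_1$ are dead. This gives the following links.

- The two hubs of a label are linked.
- A cell in the lane of an outer row or outer column is linked to the hub in the other half.
- A cell $e_{\kappa,i}\otimes f_{\lambda,i'}$ is linked to the second hub if $i<\Delta$, and to the first hub if $i\ge\Delta$. The corner in the row $e_{\kappa,i}$ is dead, by the table in §4.3.

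Finally, consider a cell $x\otimes e\otimes f$ in the lane of a neighbour $x$, and a hub $x_0\otimes e'\otimes f'$. Since $x$ and $x_0$ differ in one factor, the curve
$$(x+\zeta\varepsilon^2x_0)\otimes(e'+\varepsilon e)\otimes(f'+\varepsilon f)$$
lies in $Y$. Modulo dead cells it equals
$$\varepsilon^2\,(x\otimes e\otimes f+\zeta\,x_0\otimes e'\otimes f')+O(\varepsilon^3).$$
So these two cells are linked as well.

Adding the binomials one at a time by (C) shows that $\ker\Phi$ is reachable. This proves (b), and with it Proposition B and the Theorem. ∎
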